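\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

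\begin{document}

\title[Racah coefficients and subconvex bounds]{Racah coefficients over finite fields and subconvex bounds for $U_n\times U_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a subconvex bound for the $L$-functions attached to Fourier--Jacobi periods on definite unitary groups $U_n\times U_n$, for every $n\ge 3$. The level is a varying squarefree product of split primes, at which one of the two representations is supercuspidal, and the saving is the square root of the level. The main step is an exact formula for certain Racah coefficients of $\GL_n(\mathbb F_q)$ in terms of exterior powers of a hypergeometric sheaf.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
The conjectures of Gan, Gross and Prasad \cite{GGP} single out two basic families of $L$-functions on unitary groups:
\begin{itemize}
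\item those on $\U_{n+1}\times\U_n$, attached to Bessel periods, and
\item those on $\U_n\times\U_n$, attached to Fourier--Jacobi periods.
\end{itemize}
For the first family, subconvex bounds are known in arbitrary rank \cite{Ma,N1,HN}. Their proofs use test vectors that are localized in the sense of the orbit method. At a finite place, this requires representations of positive depth.

We consider here the second family, and representations of \emph{depth zero} at a varying set of primes. The local problem then concerns representations of $\GL_n$ over a finite field, and calls for square-root cancellation in an operator-valued sum over projective space. We diagonalize the relevant operator and identify its eigenvalues with traces of Frobenius. The subconvex bound then follows from Deligne's theorem, without amplification.

\subsection{Motivating goal: Rankin--Selberg convolutions of equal rank}
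Let $\Pi$ and $\Sigma$ be automorphic representations of $\GL_n$ over a number field, and let $C$ be the analytic conductor of $\Pi\times\Sigma$. The subconvexity problem asks for an estimate
\begin{equation}\label{eq:goal}
L(\tfrac12,\Pi\times\Sigma)\ll C^{1/4-\delta}
\end{equation}
with $\delta>0$. A great deal is known when $n=2$; see \cite{MV,HMN,HY}. We obtain \eqref{eq:goal} for every $n\ge3$ and every $\delta<1/(4n^2)$, for the conjugate self-dual pairs over CM fields described in \S\ref{sec:main}.

\subsection{Fourier--Jacobi periods}\label{sec:FJ}
Let $F$ be a totally real field with adele ring $\mathbb A$, and let $E/F$ be a totally imaginary quadratic extension. Let $V$ be a skew-hermitian space of dimension $n$ over $E$ whose unitary group $G$ is compact at every archimedean place. We give the compact quotient $[G]:=G(F)\backslash G(\mathbb A)$ its invariant probability measure.

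Fix a nontrivial character of $\mathbb A/F$, and a unitary Hecke character $\nu$ of $E$ extending the quadratic character of $E/F$. These determine a Weil representation $\Omega$ of $G(\mathbb A)$ and theta functions $\theta(g,\phi)$, $\phi\in\Omega$. For irreducible automorphic representations $\pi,\sigma\subseteq L^2([G])$, the Fourier--Jacobi period is
\[
\cP(\varphi,\varphi',\phi):=\int_{[G]}\overline{\varphi(g)}\,\varphi'(g)\,\theta(g,\phi)\,dg
\qquad(\varphi\in\pi,\ \varphi'\in\sigma).
\]
Its counterpart at a place $\fl$ is
\[
I_\fl(\varphi_\fl,\varphi'_\fl,\phi_\fl):=\int_{G(F_\fl)}
\langle\varphi_\fl,g\varphi_\fl\rangle\,\langle g\varphi'_\fl,\varphi'_\fl\rangle\,\langle g\phi_\fl,\phi_\fl\rangle\,dg .
\]

Let $S'$ be a finite set of places, containing the archimedean ones, outside which everything is unramified. Suppose that for each $\fl\in S'$, the integral $I_\fl$ converges absolutely and is not identically zero. By local multiplicity one \cite{Sun,SunZhu}, there is then a constant $\cL(\pi,\sigma)$ such that
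\begin{equation}\label{eq:defL}
|\cP(\varphi,\varphi',\phi)|^2=\cL(\pi,\sigma)\prod_{\fl\in S'}I_\fl(\varphi_\fl,\varphi'_\fl,\phi_\fl)
\end{equation}
for all factorizable vectors whose components outside $S'$ are the standard unramified unit vectors.

For everywhere tempered $\pi$ and $\sigma$, Xue \cite{Xue} conjectured, and Boisseau--Lu--Xue \cite{BLX} proved, that $\cL(\pi,\sigma)$ equals an explicit elementary factor times
\begin{equation}\label{eq:II}
\frac{L^{(S')}(\frac12,\pi_E^\vee\times\sigma_E\otimes\nu)}{L^{(S')}(1,\pi,\Ad)\,L^{(S')}(1,\sigma,\Ad)} .
\end{equation}
Here $\pi_E$ and $\sigma_E$ are the base changes to $\GL_n$ over $E$. As in \cite{NV,N1,HN}, we state our estimate for the constant $\cL(\pi,\sigma)$. The formula \eqref{eq:II} is needed only to interpret it.

\subsection{Main result}\label{sec:main}
Fix a lattice in $V$ and a finite set $S$ of places of $F$. We take $S$ to contain the archimedean and dyadic places, and all places at which $E/F$, the lattice or the two characters above are ramified. For $\fl\notin S$, the stabilizer $K_\fl$ of the lattice is given volume one. At the places in $S$ we fix arbitrary Haar measures, and vectors $\phi_\fl\in\Omega_\fl$ that are $G(F_\fl)$-finite when $\fl$ is archimedean.

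Let $\cF$ be a family of triples $(\pi,\sigma,\fq)$ with the following properties.
\begin{enumerate}[(a)]
\item $\fq$ is a squarefree ideal of $F$ whose prime divisors lie outside $S$ and split in $E$. Thus $G(F_\fp)\cong\GL_n(F_\fp)$ and $K_\fp\cong\GL_n(\fo_\fp)$ for $\fp\mid\fq$. We write $k_\fp$ for the residue field.
\item $\pi$ and $\sigma$ are irreducible automorphic representations of $G$, unramified outside $S':=S\cup\{\fp:\fp\mid\fq\}$.
\item\label{it:S} At the places in $S$, both are tempered, and there are unit vectors $\varphi_\fl,\varphi'_\fl$ for which $\prod_{\fl\in S}I_\fl(\varphi_\fl,\varphi'_\fl,\phi_\fl)$ exceeds a positive constant depending only on $\cF$.
\item\label{it:p} For $\fp\mid\fq$, the representation $\sigma_\fp$ is supercuspidal of depth zero. That is, it is compactly induced from an extension to $F_\fp^\times K_\fp$ of an irreducible cuspidal representation $\sigma_\fp^0$ of $\GL_n(k_\fp)$. Moreover, $\pi_\fp|_{K_\fp}$ contains the inflation of an irreducible generic representation $\pi_\fp^0\not\cong\sigma_\fp^0$ of $\GL_n(k_\fp)$.
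\end{enumerate}
We write $Q$ for the absolute norm of $\fq$.

\begin{example}
Condition \eqref{it:S} holds, for a suitable choice of the $\phi_\fl$, when the components at $S$ are fixed tempered representations with nonzero local integrals.

The condition on $\pi_\fp$ in \eqref{it:p} holds when $\pi_\fp$ is fully induced from a depth zero supercuspidal representation of a Levi subgroup, and is not an unramified twist of $\sigma_\fp$. Indeed, the corresponding induced representation of $\GL_n(k_\fp)$ has a generic constituent. This covers all generic unramified $\pi_\fp$, so the representation $\pi$ may be kept fixed while $\sigma$ varies.
\end{example}

\begin{theorem}\label{thm:main}
Let $n\ge3$ and $\eps>0$. For all $(\pi,\sigma,\fq)\in\cF$,
\[
\cL(\pi,\sigma)\ll_{\cF,\eps}Q^{n^2/2-1/2+\eps}.
\]
For prime $\fq$, the $\eps$ may be omitted.
\end{theorem}

Let us compare this with the convexity bound. At each of the two primes of $E$ above $\fp\mid\fq$, the parameter of $\pi_E^\vee\times\sigma_E\otimes\nu$ is tame and has no inertial invariants. Its conductor exponent is therefore $n^2$. If the components at $S$ are fixed, then the analytic conductor satisfies $C\asymp Q^{2n^2}$, and convexity gives $Q^{n^2/2+\eps}$.

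Suppose in addition that $\pi$ and $\sigma$ are everywhere tempered. The standard bound $O(Q^\eps)$ for the adjoint $L$-values in \eqref{eq:II} (compare \cite[Corollary 1.2]{N1}) then turns Theorem \ref{thm:main} into
\begin{equation}\label{eq:Lbound}
L(\tfrac12,\pi_E^\vee\times\sigma_E\otimes\nu)\ll C^{\frac14-\frac1{4n^2}+\eps}.
\end{equation}

\begin{remark}
The supercuspidality of $\sigma_\fp$ is essential to our argument. In particular, Theorem \ref{thm:main} does not cover twists of a fixed pair $(\pi,\sigma)$ by characters. We also do not treat inert primes, or the conductor-dropping case $\pi_\fp^0\cong\sigma_\fp^0$.
\end{remark}

\subsection{Related results}
Subconvex bounds on $\U_{n+1}\times\U_n$ are due to Marshall \cite{Ma} in the depth aspect and to Nelson \cite{N1} in the spectral aspect. Nelson \cite{N2} also treated standard $L$-functions on $\GL_n$.

The closest precedent for Theorem \ref{thm:main} is the work of Hu and Nelson \cite{HN}. They allow the ramified split prime to vary, again on $\U_{n+1}\times\U_n$, and obtain \eqref{eq:goal} for that family with $\delta$ of order $n^{-5}$. Their levels are even powers of the prime. Our condition \eqref{it:p} is a depth zero counterpart of their notion of a stable pair. We know of no earlier subconvex bound on $\U_n\times\U_n$ for general $n$.

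For $n=2$, the character sum in our local problem is a finite field ${}_4F_3(1)$. Sums of this type are central to the work of Conrey--Iwaniec \cite{CI} and Petrow--Young \cite{PY}. For compact unitary groups, the link between Racah coefficients and multivariable hypergeometric series goes back to \cite{HBL}.

\subsection{Division of the proof}
We use the full finite-dimensional spaces $\pi_\fp^0$ and $\sigma_\fp^0$, together with a space $\Omega_\fp^0$ of homogeneous functions on $k_\fp^n$. There are three steps.
\begin{enumerate}
\item On these spaces, $I_\fp$ is the absolute square of the unique invariant trilinear form of norm one (Lemma \ref{lem:localint}).
\item The global period is an average of that trilinear form over the values of three vector-valued automorphic forms. Two of these are controlled in $L^2$. The third is a theta function, which we control pointwise (\S\ref{sec:theta}).
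\item The trilinear form is small at \emph{every} triple of unit vectors (\S\ref{sec:trilinear}).
\end{enumerate}
The work lies in the last step. The triangle inequality there would give $\cL\ll Q^{(n^2+n-2)/2+\eps}$, which is worse than convexity. We need to save more than $Q^{(n-2)/2}$, and we save $Q^{(n-1)/2}$.

\subsection{The local problem}
Let $k$ be a finite field with $q$ elements. Let $\sigma$ now denote a cuspidal, and $\pi\not\cong\sigma$ a generic, irreducible representation of $\GL_n(k)$. For each nonzero row vector $v\in k^n$, there is an isometry $T_v:\sigma\to\pi$ commuting with the stabilizer of $v$. It is unique up to a scalar, and we choose these isometries equivariantly in $v$. The invariant trilinear form is $\sum_v\phi(v)\langle T_vx,y\rangle$.

\begin{problem}\label{prob}
Bound the operator norm of $\sum_v\phi(v)T_v$ in terms of $\|\phi\|_{\ell^2}$.
\end{problem}

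The squared norm of $\sum_v\phi(v)T_vx$ equals $\langle Rf,f\rangle$, where $f(v)=\overline{\phi(v)}\,x$ and
\begin{equation}\label{eq:R}
(Rf)(v):=\sum_{v'\neq0}T_{v'}^*\,T_v\,f(v').
\end{equation}
The order of the factors matters: with $T_v^*T_{v'}$ in their place, the operator would have norm about $q^n$. This rearrangement is a finite version of the identity $\|\varphi_1\varphi_2\|=\|\varphi_1\overline{\varphi_2}\|$, of the kind exploited by Bernstein--Reznikov \cite{BR}. A similar use of Cauchy--Schwarz for trilinear forms over finite fields appears in \cite{DLS}.

The operator $R$ commutes with $\GL_n(k)$, and its domain contains each generic irreducible representation $\rho$ exactly once. Its eigenvalues $\lambda(\rho)$ compare two ways of coupling three representations, so they are Racah coefficients, or $6j$-symbols, up to normalization.

\begin{theorem}[see Theorem \ref{thm:local}]\label{thm:intro-local}
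Each nonzero eigenvalue of $R$ satisfies
\[
|\lambda(\rho)|=(q-1)\Bigl|\sum_{m=0}^{n-1}(\pm q^{1/2})^m\,\tr(\wedge^m\Phi)\Bigr|,
\]
where $\Phi$ is the normalized Frobenius on the stalk at $1$ of a hypergeometric sheaf of rank $2n$. Consequently $\|R\|\le4^{n-1}(q-1)q^{(n-1)/2}$.
\end{theorem}

\subsection{The approach of this paper}
We apply Parseval's formula to the sum over $v'$ in \eqref{eq:R}. This replaces pairs of row vectors by pairs consisting of a row vector and a column vector. The stabilizer of such a pair contains copies of $\GL_m(k)$, $m<n$, and the operators that arise act on suitable subspaces by ratios of Rankin--Selberg gamma factors. In this way $\lambda(\rho)$ becomes a combination of Plancherel averages, over the generic representations of $\GL_m(k)$, of products of Gauss sums.

The generating function of those averages turns out to be a characteristic polynomial of Frobenius. In this last step we follow Zelingher \cite{Ze}, who expressed special values of Bessel functions through exterior powers of Kloosterman sheaves.

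\subsection{Organization of this paper}
We fix notation in \S\ref{sec:notation} and recall the formula for gamma factors in \S\ref{sec:gamma}. The Plancherel averages are evaluated in \S\ref{sec:hyp}, and the operators $T_v$ are studied in \S\ref{sec:T}. These are combined in \S\ref{sec:local} to prove the main local result, which is applied to Problem \ref{prob} in \S\ref{sec:trilinear}. The global arguments occupy \S\ref{sec:theta} and \S\ref{sec:end}.

\section{Notation}\label{sec:notation}

Representations are unitary, inner products are linear in the first variable, and $\bar\pi$ is the complex conjugate of $\pi$. The central character of an irreducible representation $\pi$ is $\omega_\pi$. Through \S\ref{sec:trilinear}, all groups are finite and $n\ge2$.

\subsection{Generic representations}
Let $k$ be a field with $q$ elements, $k_r$ its extension of degree $r$, and $\psi$ a nontrivial character of $k$. Put $G_m:=\GL_m(k)$, with $G_0$ trivial. Let $N_m$ be the upper unitriangular subgroup, and set $\psi(u):=\psi(\sum_iu_{i,i+1})$ for $u\in N_m$. The facts recalled in this section can be found in \cite{Gr,Ge,Zv}.

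The Gelfand--Graev representation $\Ind_{N_m}^{G_m}\psi$ is multiplicity-free. Its irreducible constituents are called \emph{generic}, and $\cG_m$ denotes the set of them. For $\mu\in\cG_m$, fix a unit vector $w_\mu$ on which $N_m$ acts by $\psi$; it is unique up to a scalar. The Bessel function and the Plancherel weight of $\mu$ are
\[
J_\mu(g):=\langle\mu(g)w_\mu,w_\mu\rangle,\qquad p(\mu):=\frac{\dim\mu}{[G_m:N_m]} .
\]

\subsection{Parameters}
An \emph{orbit of degree $d$} is an orbit of size $d$ for the map $\beta\mapsto\beta^q$ on the characters of $k_d^\times$. We denote an orbit by any of its members $\beta$, and its degree by $d_\beta$. Orbits of degree $d$ parametrize the irreducible cuspidal representations of $G_d$. By taking cuspidal supports, we identify $\cG_m$ with the set of multisets of orbits of total degree $m$. If $\beta$ occurs in $\mu$ with multiplicity $r_\beta(\mu)$, then
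\begin{equation}\label{eq:weight}
p(\mu)=\prod_\beta\prod_{i=1}^{r_\beta(\mu)}\frac{q^{(i-1)d_\beta}}{q^{id_\beta}-1}.
\end{equation}
In particular $p(\mu)\le(q-1)^{-m}$. Since $[G_m:N_m]=\prod_{i=1}^m(q^i-1)$, we get
\begin{equation}\label{eq:dim}
\dim\mu\le2^mq^{m(m-1)/2}.
\end{equation}

If $\pi\in\cG_n$ corresponds to the orbits $\alpha_1,\dots,\alpha_s$, of degrees $d_1,\dots,d_s$, then we put
\[
A_\pi:=k_{d_1}\times\dots\times k_{d_s},\qquad
\alpha_\pi:=\alpha_1\otimes\dots\otimes\alpha_s,\qquad s_\pi:=(-1)^s .
\]
Thus $A_\pi$ is an \'etale $k$-algebra of degree $n$, and $\alpha_\pi$ is a character of $A_\pi^\times$.

\subsection{Mirabolic subgroups}\label{sec:mirabolic}
Let $e$ be the row vector $(0,\dots,0,1)$, and let $\epsilon_1,\dots,\epsilon_n$ be the standard column vectors. Define
\[
P:=\{g\in G_n:eg=e\},\qquad P':=\{g\in G_n:g\epsilon_1=\epsilon_1\}.
\]
Both groups contain $N_n$. The representation $\Ind_{N_n}^P\psi$ is irreducible, and it is the restriction to $P$ of every irreducible cuspidal representation of $G_n$.

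The same holds for $P'$. Indeed, inverse transpose followed by conjugation by an antidiagonal matrix with alternating signs exchanges $P$ and $P'$, and preserves $N_n$, $\psi$ and cuspidality.

\section{Gamma factors}\label{sec:gamma}

Let $\pi\in\cG_n$, and let $\beta$ be a character of $k_r^\times$. Write $\mathrm N_1$ and $\mathrm N_2$ for the norms from $A_\pi\otimes k_r$ to $A_\pi$ and to $k_r$, and $\tr$ for the trace to $k$. We define
\[
g_r(\pi,\beta):=(-1)^nq^{-nr/2}\sum_{x\in(A_\pi\otimes k_r)^\times}
\alpha_\pi^{-1}(\mathrm N_1x)\,\beta(\mathrm N_2x)\,\psi(\tr x).
\]
The substitution given by the Frobenius of $k_r$ shows that this is unchanged by $\beta\mapsto\beta^q$. For an orbit $\beta$, we abbreviate $g(\pi,\beta):=g_{d_\beta}(\pi,\beta)$.

\begin{lemma}\label{lem:gauss}
Let $\beta$ be an orbit of degree $d$.
\begin{enumerate}[(i)]
\item If $d\mid r$, then $g_r(\pi,\beta\circ\mathrm N_{k_r/k_d})=g(\pi,\beta)^{r/d}$.
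\item If $\pi$ is cuspidal and $d<n$, then $|g(\pi,\beta)|=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the Hasse--Davenport relation for the \'etale $k_d$-algebra $A_\pi\otimes k_d$. With the sign $(-1)^n$, its Gauss sum is the eigenvalue of Frobenius on a one-dimensional cohomology group \cite[Sommes trig., \S4]{SGA}.

For (ii), the sum is a product of ordinary Gauss sums over the field factors of $k_n\otimes k_d$. If one of the characters involved were trivial, then $\beta$ and a conjugate of $\alpha_\pi$ would agree after composition with norms. This is impossible, because their orbits have different sizes.
\end{proof}

For $0\le m<n$, $\pi\in\cG_n$ and $\mu\in\cG_m$, set
\[
\gamma(\pi,\mu):=\sum_{x\in N_m\backslash G_m}
J_\pi\begin{pmatrix}0&1_{n-m}\\x&0\end{pmatrix}\overline{J_\mu(x)} .
\]
For $m=0$, this is $1$. We use the following known evaluation.

\begin{theorem}[\cite{Ze}; see also \cite{YZ,SZ}]\label{thm:gamma}
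For all such $\pi$ and $\mu$,
\[
\gamma(\pi,\mu)=q^{-m(n-m-1)/2}\,\omega_\mu(-1)^{n-1}\cdot s_\pi^m\prod_\beta g(\pi,\beta)^{r_\beta(\mu)} .
\]
\end{theorem}

In the notation of those papers, the expression after the dot is the tensor product factor $\eps_0(\pi\times\mu^\vee,\psi)$. The cuspidal case is treated in \cite{YZ}, and the passage to generic representations rests on the multiplicativity theorem of \cite{SZ}.

\section{Hypergeometric sums}\label{sec:hyp}

\subsection{Statement of result}
In this section, $\sigma\in\cG_n$ is cuspidal, and $\pi,\rho\in\cG_n$ are both different from $\sigma$. For an orbit $\beta$ and for $\mu\in\cG_m$, put
\[
h(\beta):=g(\pi,\beta)\,g(\rho,\beta)\,\overline{g(\sigma,\beta)}^{\,2},\qquad
h(\mu):=\prod_\beta h(\beta)^{r_\beta(\mu)} .
\]
By Lemma \ref{lem:gauss} and Theorem \ref{thm:gamma}, for $m<n$ we have $\gamma(\sigma,\mu)\neq0$ and
\begin{equation}\label{eq:ratio}
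\frac{\gamma(\pi,\mu)\,\gamma(\rho,\mu)}{\gamma(\sigma,\mu)^2}=(s_\pi s_\rho)^m\,h(\mu).
\end{equation}

\begin{proposition}\label{prop:hyp}
There is an endomorphism $\Phi=\Phi(\pi,\rho;\sigma)$ of a complex vector space of dimension $2n-1$, with eigenvalues of absolute value at most $1$, such that for every $m\ge0$,
\[
\sum_{\mu\in\cG_m}p(\mu)h(\mu)=(-q^{-1/2})^m\,\tr(\wedge^m\Phi).
\]
\end{proposition}

\subsection{Construction of $\Phi$}
Let $A:=A_\pi\times A_\rho$ and $B:=A_\sigma\times A_\sigma$, with characters $\alpha:=\alpha_\pi\otimes\alpha_\rho$ and $\alpha':=\alpha_\sigma\otimes\alpha_\sigma$. Let $X$ be the $k$-variety of pairs $(x,y)$ of units of $A$ and $B$ having equal norms. It has dimension $4n-1$.

Fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. The Lang and Artin--Schreier torsors provide a rank one lisse sheaf $\mathcal M$ on $X$, of finite order, whose trace function on $X(k_r)$ is
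\[
t_r(x,y)=\alpha^{-1}(\mathrm N_1x)\,\alpha'(\mathrm N_1y)\,\psi(\tr x-\tr y).
\]

\begin{lemma}\label{lem:katz}
The groups $H^i_c(X_{\bar k},\mathcal M)$ vanish for $i\neq4n-1$. The remaining group has dimension $2n-1$, and its Frobenius eigenvalues have absolute value at most $q^{(4n-1)/2}$.
\end{lemma}

\begin{proof}
Pass to a finite extension of $k$ that splits $A$ and $B$. Then $X$ becomes the subvariety $x_1\cdots x_{2n}=y_1\cdots y_{2n}$ of $\mathbb G_m^{4n}$, and $\mathcal M$ becomes the sheaf attached to
\[
\prod_i\chi_i(x_i)\prod_j\overline{\chi'_j(y_j)}\cdot\psi\Bigl(\sum_ix_i-\sum_jy_j\Bigr).
\]
The $\chi_i$ are the inverses of the members of the orbits of $\pi$ and $\rho$, composed with norms. The $\chi'_j$ arise likewise from the orbit of $\sigma$, taken twice. That orbit has degree $n$, so it occurs in no element of $\cG_n$ other than $\sigma$. Hence no $\chi_i$ equals any $\chi'_j$.

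By proper base change, the cohomology in question is, up to a shift, the stalk at $1$ of Katz's hypergeometric complex of type $(2n,2n)$. For disjoint lists of characters, \cite[Theorem 8.4.2]{Ka} says that this complex is a single sheaf, corresponding to $i=4n-1$. That sheaf is lisse of rank $2n$ on $\mathbb G_m-\{1\}$ and is extended from there by direct image. Its local monodromy at $1$ is a pseudoreflection. The stalk at $1$ therefore has dimension $2n-1$.

The last assertion is Deligne's bound \cite[Th\'eor\`eme 3.3.1]{De} for the weights of the compactly supported cohomology of a sheaf of weight zero.
\end{proof}

We define $\Phi$ to be $q^{-(4n-1)/2}$ times the geometric Frobenius on $H_c^{4n-1}(X_{\bar k},\mathcal M)$.

\subsection{Proof of Proposition \ref{prop:hyp}}
Every character of $k_r^\times$ is the composition with the norm of a unique member of a unique orbit of degree dividing $r$. We apply in turn Lemma \ref{lem:gauss}(i), orthogonality of characters, and the Grothendieck--Lefschetz formula:
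\begin{equation}\label{eq:powersum}
\begin{aligned}
\sum_{\beta:\,d_\beta\mid r}d_\beta\,h(\beta)^{r/d_\beta}
&=\sum_{\chi\in\widehat{k_r^\times}}g_r(\pi,\chi)\,g_r(\rho,\chi)\,\overline{g_r(\sigma,\chi)}^{\,2}\\
&=(q^r-1)\,q^{-2nr}\sum_{(x,y)\in X(k_r)}t_r(x,y)\\
&=-(q^r-1)\,q^{-r/2}\,\tr(\Phi^r).
\end{aligned}
\end{equation}

For $a>1$, Euler's identity reads
\[
\sum_{j\ge0}y^j\prod_{i=1}^j\frac{a^{i-1}}{a^i-1}
=\prod_{i\ge1}(1-ya^{-i})^{-1}
=\exp\sum_{j\ge1}\frac{y^j}{j(a^j-1)} .
\]
Use it for each orbit $\beta$, with $a=q^{d_\beta}$ and $y=h(\beta)z^{d_\beta}$, and multiply. By \eqref{eq:weight} and \eqref{eq:powersum}, we obtain an identity of formal power series:
\begin{align*}
\sum_{m\ge0}z^m\sum_{\mu\in\cG_m}p(\mu)h(\mu)
&=\exp\sum_{r\ge1}\frac{z^r}{r(q^r-1)}\sum_{\beta:\,d_\beta\mid r}d_\beta\,h(\beta)^{r/d_\beta}\\
&=\exp\Bigl(-\sum_{r\ge1}\frac{(q^{-1/2}z)^r}{r}\tr(\Phi^r)\Bigr)
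=\det(1-q^{-1/2}z\Phi).
\end{align*}
The proposition follows by comparing coefficients. \qed

\section{Mirabolic intertwiners}\label{sec:T}

Throughout this section, $\sigma\in\cG_n$ is cuspidal and $\pi\in\cG_n$.

\subsection{Definitions}
By \S\ref{sec:mirabolic} and Frobenius reciprocity, the spaces $\Hom_P(\sigma,\pi)$ and $\Hom_{P'}(\sigma,\pi)$ are one-dimensional. Let $T$ and $T'$ be their respective elements that send $w_\sigma$ to $w_\pi$. These are isometries, because $\sigma$ is irreducible under $P$ and under $P'$.

For a nonzero row vector $v=eg$ and a nonzero column vector $\xi=g^{-1}\epsilon_1$, where $g\in G_n$, put
\[
T_v:=\pi(g)^{-1}T\sigma(g),\qquad T'_\xi:=\pi(g)^{-1}T'\sigma(g).
\]
These do not depend on the choice of $g$. We also set $T_0:=T'_0:=0$. Then for all $v$, $\xi$ and $g$,
\begin{equation}\label{eq:equiv}
T_{vg}=\pi(g)^{-1}T_v\,\sigma(g),\qquad T'_{g^{-1}\xi}=\pi(g)^{-1}T'_\xi\,\sigma(g).
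\end{equation}

\subsection{The functional equation}
The next lemma is the functional equation for $\GL_n\times\GL_n$ over $k$, written in terms of operators.

\begin{lemma}\label{lem:fourier}
Suppose that $\pi\not\cong\sigma$. For each sign, there is a scalar $c_\pm$ of absolute value $1$ such that for all column vectors $\xi$,
\[
q^{-n/2}\sum_v\psi(\pm v\xi)\,T_v=c_\pm T'_\xi .
\]
In particular, $\sum_vT_v=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:equiv}, the left side has the same equivariance in $\xi$ as $T'_\xi$. Its value at $0$ thus lies in $\Hom_{G_n}(\sigma,\pi)=0$, and its value at $\epsilon_1$ lies in $\mathbb CT'$. This proves the identity for some scalar $c_\pm$. Parseval's formula for the Hilbert--Schmidt norm gives $|c_\pm|=1$.
\end{proof}

\subsection{Eigenvectors}
Let $0\le m<n$. We embed $G_m$ in $P$ by $x\mapsto\diag(x,1_{n-m})$. For $\mu\in\cG_m$, let $w^\mu$ be the $\mu$-isotypic component of $w_\sigma$ under $G_m$.

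\begin{lemma}\label{lem:eigen}
We have $w_\sigma=\sum_{\mu\in\cG_m}w^\mu$ and $\|w^\mu\|^2=p(\mu)$. Moreover,
\[
(T'_{\epsilon_{m+1}})^*\,T\,w^\mu=\frac{\gamma(\pi,\mu)}{\gamma(\sigma,\mu)}\,w^\mu .
\]
\end{lemma}

\begin{proof}
Let $Y_m$ be the group of all $u\in N_n$ whose upper left block of size $m+1$ is the identity. Let $\sigma_m\subseteq\sigma$ be the subspace on which $Y_m$ acts by $\psi$. We claim that
\begin{equation}\label{eq:basis}
\text{the vectors $\sigma(x)w_\sigma$, for $x\in G_m/N_m$, form an orthonormal basis of $\sigma_m$.}
\end{equation}

For $m=n-1$, the group $Y_m$ is trivial. The claim then follows from $\sigma|_P\cong\Ind_{N_n}^P\psi$ and $P/N_n=G_{n-1}/N_{n-1}$.

Suppose that \eqref{eq:basis} holds for some $m\ge1$. The group $Y_{m-1}$ is generated by $Y_m$ and the matrices $u(b)$, $b\in k^m$, that have $b$ above the diagonal in column $m+1$ and agree with the identity elsewhere. The matrix $u(b)$ acts on $\sigma(x)w_\sigma$ by the scalar $\psi((x^{-1}b)_m)$. This equals $\psi(b_m)$ for all $b$ exactly when the last row of $x$ is $(0,\dots,0,1)$, that is, when $x\in G_{m-1}N_m$. So \eqref{eq:basis} holds for $m-1$, and hence for all $m$.

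It follows that $\sigma_m\cong\Ind_{N_m}^{G_m}\psi$, with $w_\sigma$ as the standard generator. This gives the decomposition of $w_\sigma$. Applying the usual isotypic projector and averaging over $N_m$, we find
\begin{equation}\label{eq:wmu}
w^\mu=\frac{\dim\mu}{|G_m|}\sum_{x\in G_m}\overline{J_\mu(x)}\,\sigma(x)w_\sigma .
\end{equation}
In particular, $\|w^\mu\|^2=\langle w^\mu,w_\sigma\rangle=p(\mu)$.

The groups $Y_m$ and $G_m$ fix both $e$ and $\epsilon_{m+1}$, so they commute with $(T'_{\epsilon_{m+1}})^*T$. That operator therefore preserves $\sigma_m$. Since $\sigma_m$ is multiplicity-free, the operator multiplies $w^\mu$ by a scalar $c$.

To find $c$, let $g_m:=\left(\begin{smallmatrix}0&1_{n-m}\\1_m&0\end{smallmatrix}\right)$. Then $\epsilon_{m+1}=g_m^{-1}\epsilon_1$, and so
\[
T'_{\epsilon_{m+1}}\,\sigma(g_m)^{-1}w_\sigma=\pi(g_m)^{-1}w_\pi .
\]
Consequently
\[
c\,\langle w^\mu,\sigma(g_m)^{-1}w_\sigma\rangle=\langle Tw^\mu,\pi(g_m)^{-1}w_\pi\rangle .
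\]
Insert \eqref{eq:wmu}, and use that $T\sigma(x)w_\sigma=\pi(x)w_\pi$ for $x\in G_m$. The two sides become $c\,p(\mu)\gamma(\sigma,\mu)$ and $p(\mu)\gamma(\pi,\mu)$. Since $\gamma(\sigma,\mu)\neq0$, this determines $c$.
\end{proof}

\section{Main local result}\label{sec:local}

\subsection{Statement of result}
Let $\sigma\in\cG_n$ be cuspidal, and let $\pi\in\cG_n$ with $\pi\not\cong\sigma$. Let $\mathcal V$ be the space of functions $f:k^n-\{0\}\to\sigma$, with the $\ell^2$-norm and the action $(gf)(v):=\sigma(g)f(vg)$. Then
\[
\mathcal V\cong\Ind_P^{G_n}(\sigma|_P)\cong\Ind_{N_n}^{G_n}\psi\cong\bigoplus_{\rho\in\cG_n}\rho .
\]
By \eqref{eq:equiv}, the operator $R$ defined on $\mathcal V$ by \eqref{eq:R} commutes with $G_n$. It therefore acts on each summand $\rho$ by a scalar $\lambda(\rho)$.

\begin{theorem}\label{thm:local}
If $\rho\cong\sigma$ or $\omega_\pi\omega_\rho\neq\omega_\sigma^2$, then $\lambda(\rho)=0$. Otherwise, there is a scalar $c$ of absolute value $1$ such that
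\[
\lambda(\rho)=c\,(q-1)\sum_{m=0}^{n-1}\bigl(-s_\pi s_\rho\,q^{1/2}\bigr)^m\,\tr\bigl(\wedge^m\Phi(\pi,\rho;\sigma)\bigr).
\]
In particular,
\begin{equation}\label{eq:Rbound}
\|R\|\le4^{n-1}(q-1)\,q^{(n-1)/2}.
\end{equation}
\end{theorem}

\subsection{The proof}
Let $U_v,U'_\xi:\sigma\to\rho$ be the operators of \S\ref{sec:T} formed with $\rho$ in place of $\pi$, and write $U:=U_e$. For $z\in\rho$, set $f_z(v):=U_v^*z$. By \eqref{eq:equiv}, the map $z\mapsto f_z$ is an embedding of $\rho$ in $\mathcal V$.

Evaluate the equation $Rf_z=\lambda(\rho)f_z$ at $e$, with $z=Ux$ and $x\in\sigma$. Since $U^*U=1$, we get
\begin{equation}\label{eq:lambda}
\sum_vT_v^*\,T\,U_v^*\,U=\lambda(\rho)\cdot1_\sigma .
\end{equation}
If $\rho=\sigma$, then $U_v=1$ for all $v\neq0$, and the left side vanishes by Lemma \ref{lem:fourier}.

Assume from now on that $\rho\not\cong\sigma$. Apply Lemma \ref{lem:fourier} to $T_v$ with the sign $+$, and to $U_v$ with the sign $-$. Orthogonality of additive characters then converts \eqref{eq:lambda} into
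\begin{equation}\label{eq:lambda2}
\lambda(\rho)=c\sum_{\xi\neq0}\langle D_\xi w_\sigma,w_\sigma\rangle,
\qquad D_\xi:=(T'_\xi)^*T\,(U'_\xi)^*U,
\end{equation}
with $|c|=1$. For $a\in k^\times$ and $u\in N_n$, the relations \eqref{eq:equiv} give
\[
D_{a\xi}=(\omega_\sigma^2\omega_\pi^{-1}\omega_\rho^{-1})(a)\,D_\xi,\qquad
D_{u\xi}=\sigma(u)D_\xi\,\sigma(u)^{-1}.
\]
The first of these shows that $\lambda(\rho)=0$ unless $\omega_\pi\omega_\rho=\omega_\sigma^2$.

When that equality holds, the summand in \eqref{eq:lambda2} is constant on the orbits of $k^\times N_n$. Those orbits are represented by $\epsilon_{m+1}$ for $0\le m<n$, and the orbit of $\epsilon_{m+1}$ has $(q-1)q^m$ elements. Applying Lemma \ref{lem:eigen} to both $\pi$ and $\rho$, we obtain
\begin{equation}\label{eq:lambda3}
\lambda(\rho)=c\,(q-1)\sum_{m=0}^{n-1}q^m\sum_{\mu\in\cG_m}p(\mu)\,
\frac{\gamma(\pi,\mu)\,\gamma(\rho,\mu)}{\gamma(\sigma,\mu)^2}.
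\end{equation}
The stated formula now follows from \eqref{eq:ratio} and Proposition \ref{prop:hyp}.

Finally, the summands $\rho$ of $\mathcal V$ are mutually orthogonal, so $\|R\|=\max_\rho|\lambda(\rho)|$. We have $|\tr(\wedge^m\Phi)|\le\binom{2n-1}{m}$ and $\sum_{m<n}\binom{2n-1}{m}=4^{n-1}$. This gives \eqref{eq:Rbound}. \qed

\begin{example}
Take $n=q=2$, so that $G_2$ is the symmetric group on three letters. Let $\sigma$ be the sign character, and let $\pi=\rho$ be the two-dimensional representation. The $T_v$ are three unit vectors with sum zero, and $R$ is their Gram matrix. Its eigenvalues are $0,\frac32,\frac32$. On the other hand, $\gamma(\pi,1)=\frac12$ and $\gamma(\sigma,1)=-1$ for $m=1$. The sum in \eqref{eq:lambda3} is thus $1+2\cdot\frac14=\frac32$.
\end{example}

\begin{remark}
The power of $q$ in \eqref{eq:Rbound} cannot be lowered. If $\pi$ is also cuspidal, then each $T_v$ with $v\neq0$ is unitary, so the squared Hilbert--Schmidt norm of $R$ is $(q^n-1)^2\dim\sigma$. By the condition on central characters, $R$ has rank at most $(q^n-1)\dim\sigma/(q-1)$. Hence $\|R\|^2\ge(q-1)(q^n-1)$.
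\end{remark}

\section{Trilinear forms estimates}\label{sec:trilinear}

Let $(k,\pi,\sigma)$ be as in \S\ref{sec:local}. The group $G_n$ acts on $\ell^2(k^n-\{0\})$ by $(g\phi)(v):=\phi(vg)$. Let $\Omega^0$ be the subrepresentation defined by
\begin{equation}\label{eq:homog}
\phi(av)=(\omega_\pi\omega_\sigma^{-1})(a)\,\phi(v)\qquad(a\in k^\times).
\end{equation}
Its dimension is $(q^n-1)/(q-1)$.

By Frobenius reciprocity, the invariant functionals on $\bar\pi\otimes\sigma\otimes\ell^2(k^n-\{0\})$ form a line, spanned by
\[
\Lambda(\bar y\otimes x\otimes\phi):=\sum_v\phi(v)\langle T_vx,y\rangle .
\]
Since the center acts trivially on $\Lambda$, it factors through the orthogonal projection onto $\bar\pi\otimes\sigma\otimes\Omega^0$. Its squared norm is
\begin{equation}\label{eq:normLambda}
\|\Lambda\|^2=\sum_{v\neq0}\tr(T_v^*T_v)=(q^n-1)\dim\sigma .
\end{equation}

To allow composite levels, we consider finitely many triples $(k_i,\pi_i,\sigma_i)$ of this kind, where $k_i$ now denotes an arbitrary finite field, with $q_i$ elements. Put
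\[
\boldsymbol\pi:=\bigotimes_i\pi_i,\qquad
\boldsymbol\sigma:=\bigotimes_i\sigma_i,\qquad
\boldsymbol\Omega:=\bigotimes_i\Omega_i^0,\qquad
\cH:=\bar{\boldsymbol\pi}\otimes\boldsymbol\sigma\otimes\boldsymbol\Omega .
\]
The vectors in $\cH$ fixed by $\prod_i\GL_n(k_i)$ form a line. Let $t$ be a unit vector in that line.

\begin{proposition}\label{prop:trilinear}
For all $y\in\boldsymbol\pi$, $x\in\boldsymbol\sigma$ and $\phi\in\boldsymbol\Omega$, not necessarily factorizable,
\[
\dim\cH\cdot|\langle\bar y\otimes x\otimes\phi,t\rangle|^2
\le\|x\|^2\|y\|^2\|\phi\|^2\prod_i8^nq_i^{(n^2-1)/2}.
\]
\end{proposition}

\begin{proof}
Let $v=(v_i)$ run over tuples of nonzero row vectors. Let $T_v$, $\Lambda$ and $R$ denote the tensor products of the corresponding objects for the individual $i$. With $f(v):=\overline{\phi(v)}\,x$, we have
\[
\Bigl\|\sum_v\phi(v)T_vx\Bigr\|^2
=\sum_{v,v'}\phi(v)\overline{\phi(v')}\,\langle T_{v'}^*T_vx,x\rangle
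=\langle Rf,f\rangle .
\]
The norm of $R$ is the product of the norms of its factors $R_i$. Hence
\[
|\Lambda(\bar y\otimes x\otimes\phi)|^2\le\|x\|^2\|y\|^2\|\phi\|^2\prod_i\|R_i\| .
\]
We have $|\langle\,\cdot\,,t\rangle|=|\Lambda(\,\cdot\,)|/\|\Lambda\|$, and \eqref{eq:normLambda} gives
\[
\frac{\dim\cH}{\|\Lambda\|^2}=\prod_i\frac{\dim\pi_i}{q_i-1}.
\]
It remains to note that, by \eqref{eq:dim} and \eqref{eq:Rbound},
\[
\frac{\dim\pi_i}{q_i-1}\,\|R_i\|\le2^nq_i^{n(n-1)/2}\cdot4^{n-1}q_i^{(n-1)/2}\le8^nq_i^{(n^2-1)/2}.\qedhere
\]
\end{proof}

\section{Theta functions}\label{sec:theta}

We return to the global notation of \S\ref{sec:FJ} and \S\ref{sec:main}. Let $n\ge3$ and $(\pi,\sigma,\fq)\in\cF$. Implied constants depend only on $\cF$ and the data fixed there.

\subsection{Test functions}
Let $\fp\mid\fq$. We may realize $\Omega_\fp$ on the Schwartz functions on $F_\fp^n$, with the $L^2$ inner product and the action
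\[
(g\phi)(v)=\nu_\fp(\det g)\,|\det g|^{1/2}\,\phi(vg).
\]
Here $\nu_\fp$ is an unramified unitary character. The standard unramified vector is the characteristic function of $\fo_\fp^n$.

Let $\Omega_\fp^0$ be the space \eqref{eq:homog} attached to $(k_\fp,\pi_\fp^0,\sigma_\fp^0)$. We regard its elements as functions supported on the primitive vectors of $\fo_\fp^n$ and constant modulo $\fp$. This embeds $\Omega^0_\fp$ in $\Omega_\fp$, equivariantly for $K_\fp$, and we rescale the embedding to make it isometric. The support condition implies that for $\phi\in\Omega_\fp^0$ and $g\in F_\fp^\times K_\fp$,
\begin{equation}\label{eq:support}
\langle g\phi,\phi\rangle=0\quad\text{unless }g\in K_\fp .
\end{equation}

Put $\boldsymbol\Omega:=\bigotimes_{\fp\mid\fq}\Omega_\fp^0$. We complete each $\phi\in\boldsymbol\Omega$ to a vector $\tilde\phi\in\Omega$, using the fixed vectors $\phi_\fl$ at the places in $S$ and the standard vectors outside $S'$.

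\subsection{A pointwise bound}
Let $Z\cong\U_1$ be the center of $G$. We use the following form of the Siegel--Weil formula: for $n\ge3$, there is a constant $c_0>0$ such that for all $\phi\in\Omega$,
\begin{equation}\label{eq:SW}
\int_{[G]}|\theta(g,\phi)|^2\,dg=c_0\sum_{z\in Z(F)}\langle z\phi,\phi\rangle,
\end{equation}
and the series converges absolutely. This is Weil's theorem \cite{We,Ic} for the dual pair $(G,\U_{1,1})$, in the range where the Eisenstein series converges. The Eisenstein series has been written as a sum over the isotropic lines of the doubled one-dimensional space, which are the graphs of the elements of $Z(F)$. It is the usual first step in the Rallis inner product formula; see \cite[\S2]{Li}.

\begin{lemma}\label{lem:theta}
Let $\mathcal B$ be an orthonormal basis of $\boldsymbol\Omega$. Then
\[
\sup_{g\in[G]}\ \sum_{\phi\in\mathcal B}|\theta(g,\tilde\phi)|^2\ll\dim\boldsymbol\Omega .
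\]
\end{lemma}

\begin{proof}
Denote the sum by $b(g)$. It does not depend on $\mathcal B$, which we may thus take to consist of factorizable vectors.

Let $\phi^\circ\in\Omega$ have the components $\phi_\fl$ at $S$ and the standard components at all other places. This vector is independent of $\fq$. For $\phi\in\mathcal B$ and $z\in Z(F)$, we claim that
\[
|\langle z\tilde\phi,\tilde\phi\rangle|\le|\langle z\phi^\circ,\phi^\circ\rangle| .
\]
Indeed, by \eqref{eq:support}, the left side vanishes unless $z\in K_\fp$ for every $\fp\mid\fq$. In that case its factors at those primes are at most $1$, while the corresponding factors on the right equal $1$. All other factors agree. By \eqref{eq:SW} and its absolute convergence for $\phi^\circ$, we deduce that $\int_{[G]}b\ll\dim\boldsymbol\Omega$.

The function $b$ is right invariant under $K_\fl$ for every $\fl\notin S$. For $\fl\mid\fq$, this holds because $K_\fl$ acts unitarily on $\boldsymbol\Omega$. It is also invariant under the stabilizer of $\phi_\fl$ at each finite place $\fl\in S$. At the archimedean places, it involves only a fixed finite set of irreducible representations of the compact groups $G(F_\fl)$.

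Since $G$ has finite class numbers, these conditions place $b$ in a finite-dimensional space of continuous functions on $[G]$ that is independent of $(\pi,\sigma,\fq)$. On that space, the supremum norm is bounded by a constant times the $L^1$-norm. As $b\ge0$, the lemma follows.
\end{proof}

\section{Completion of the proof}\label{sec:end}

For $\fp\mid\fq$, fix an isometric copy of $\pi_\fp^0$ in $\pi_\fp$. We identify $\sigma_\fp^0$ with the subspace of the compactly induced representation $\sigma_\fp$ consisting of functions supported on $F_\fp^\times K_\fp$. Let $t_\fp$ be an invariant unit vector in $\overline{\pi_\fp^0}\otimes\sigma_\fp^0\otimes\Omega_\fp^0$.

\begin{lemma}\label{lem:localint}
The integral $I_\fp$ converges absolutely. For $y\in\pi_\fp^0$, $x\in\sigma_\fp^0$ and $\phi\in\Omega_\fp^0$,
\[
I_\fp(y,x,\phi)=|\langle\bar y\otimes x\otimes\phi,t_\fp\rangle|^2 .
\]
\end{lemma}

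\begin{proof}
The matrix coefficients of $\sigma_\fp$ are compactly supported modulo the center. Those of $\pi_\fp$ are bounded, and those of $\Omega_\fp$ decay like $\min(|z|,|z|^{-1})^{n/2}$ along the center. This gives absolute convergence.

For $x\in\sigma_\fp^0$, the coefficient $\langle gx,x\rangle$ vanishes off $F_\fp^\times K_\fp$. By \eqref{eq:support}, the integral therefore reduces to one over $K_\fp$. Averaging over $K_\fp$ is the orthogonal projection onto $\mathbb Ct_\fp$.
\end{proof}

In particular, $I_\fp$ is not identically zero. Together with condition \eqref{it:S}, this shows that $\cL(\pi,\sigma)$ is defined.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the notation of \S\ref{sec:trilinear} for the triples $(k_\fp,\pi_\fp^0,\sigma_\fp^0)$ with $\fp\mid\fq$, and take $t:=\bigotimes_\fp t_\fp$.

Complete $y\in\boldsymbol\pi$ and $x\in\boldsymbol\sigma$ to automorphic forms $\tilde y\in\pi$ and $\tilde x\in\sigma$, using the unit vectors of condition \eqref{it:S} at $S$ and the standard vectors outside $S'$. The maps $y\mapsto\tilde y$ and $x\mapsto\tilde x$ are isometries into $L^2([G])$. For $g\in[G]$, define $Y(g)\in\boldsymbol\pi$, $X(g)\in\boldsymbol\sigma$ and $\Theta(g)\in\boldsymbol\Omega$ by
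\[
\tilde y(g)=\langle y,Y(g)\rangle,\qquad
\tilde x(g)=\langle x,X(g)\rangle,\qquad
\theta(g,\tilde\phi)=\langle\phi,\Theta(g)\rangle .
\]
Summing over orthonormal bases, and applying Lemma \ref{lem:theta} to $\Theta$, we find
\begin{equation}\label{eq:norms}
\int_{[G]}\|Y\|^2=\dim\boldsymbol\pi,\qquad
\int_{[G]}\|X\|^2=\dim\boldsymbol\sigma,\qquad
\sup_{[G]}\|\Theta\|^2\ll\dim\boldsymbol\Omega .
\end{equation}

Consider the linear functional on $\cH$ given by
\[
\cP_0(u):=\int_{[G]}\bigl\langle u,\ \overline{Y(g)}\otimes X(g)\otimes\Theta(g)\bigr\rangle\,dg .
\]
It satisfies $\cP_0(\bar y\otimes x\otimes\phi)=\cP(\tilde y,\tilde x,\tilde\phi)$. It is therefore invariant under $\prod_{\fp\mid\fq}K_\fp$, and so
\[
\cP_0(u)=\langle u,t\rangle\,\cP_0(t).
\]
Choose factorizable $y,x,\phi$ with $\langle\bar y\otimes x\otimes\phi,t\rangle\neq0$, and insert them in \eqref{eq:defL}. By Lemma \ref{lem:localint}, the factor $|\langle\bar y\otimes x\otimes\phi,t\rangle|^2$ appears on both sides. Cancelling it gives
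\[
\cL(\pi,\sigma)\prod_{\fl\in S}I_\fl(\varphi_\fl,\varphi'_\fl,\phi_\fl)=|\cP_0(t)|^2 .
\]

We estimate the integrand of $\cP_0(t)$ at each point $g$ by Proposition \ref{prop:trilinear}. If $r$ is the number of prime factors of $\fq$, this yields
\[
|\cP_0(t)|^2\le\frac{8^{nr}Q^{(n^2-1)/2}}{\dim\cH}
\Bigl(\int_{[G]}\|Y\|\,\|X\|\,\|\Theta\|\Bigr)^2 .
\]
By Cauchy--Schwarz and \eqref{eq:norms}, the square of the integral is $\ll\dim\cH$. Condition \eqref{it:S} now gives
\[
\cL(\pi,\sigma)\ll8^{nr}Q^{(n^2-1)/2}.
\]
Since $8^{nr}\ll_\eps Q^\eps$, both assertions of the theorem follow.
\end{proof}

\end{document}
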